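\documentclass[reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Tl}{\mathsf{T}}
\newcommand{\Aff}{\mathrm{AGL}_1(p)}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{Modular rings of invariants as cohomology rings of spaces}
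\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an odd prime $p$ we determine which finitely generated, integrally closed domains occur as the mod $p$ cohomology ring of a space. They are the rings of invariants $\Fp[V]^W$ for which $W$ lifts to the $p$-adic integers and every element of order $p$ in $W$ satisfies one explicit local condition. This solves, at odd primes, the realization problem left open by the Adams--Wilkerson theorem, and extends the solution of Steenrod's problem from polynomial rings to all normal domains. The condition is forced by the fusion of extraspecial $p$-groups in a realization. The realizing spaces come from a single construction, which uses no classification of reflection groups or of $p$-compact groups. As a consequence, a cohomology ring that is a normal domain is always Cohen--Macaulay.
\end{abstract}

\maketitle

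\section{Introduction}

Steenrod asked in \cite{St} which graded algebras occur as the cohomology ring of a space. For a large class of algebras, Adams--Wilkerson \cite{AW} turned this into a question about finite linear groups. Fix an odd prime $p$, and call a connected graded $\Fp$-algebra a \emph{normal domain} if it is a finitely generated, integrally closed domain. For a finite-dimensional $\Fp$-vector space $V$, let $\Fp[V]$ be the symmetric algebra on $V^*$, with generators in degree $2$ and the usual Steenrod operations. By \cite{AW}, as sharpened by Dwyer--Miller--Wilkerson \cite{DMW}, a normal domain that is the mod $p$ cohomology of a space has the form $\Fp[V]^W$. Moreover the group $W\leq GL(V)$ \emph{lifts}, meaning that $V\cong L/pL$ for some $\Zp W$-lattice $L$. What remains is to decide which groups $W$ occur.

When $p$ does not divide $|W|$ they all do, by the construction of Clark--Ewing \cite{CE}. In this case the inclusion of the invariants has a retraction that satisfies Frobenius reciprocity. Ragnarsson--Stancu \cite{RS} made that property the basis of a generalized Adams--Wilkerson theorem, in which saturated fusion systems take the place of $W$ and the double Burnside ring takes the place of cohomology. In this paper we stay in cohomology and take up the \emph{modular} case, where $p$ divides $|W|$. Fusion turns out to decide this case too.

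The modular case is understood when the ring of invariants is polynomial. Realizations were constructed family by family by Quillen \cite{Qu}, Zabrodsky \cite{Za}, Aguad\'e \cite{Ag}, and Notbohm and Oliver \cite{No1}. The complete answer is due to Notbohm \cite{No2}, and also follows from the classification of $p$-compact groups \cite{AGMV,AG}. That work rests on two facts: $W$ is a reflection group, so it belongs to a known list, and the loop space of a realization has finite cohomology. Neither is available for a general modular group, and we know of no earlier criterion in that generality.

Our criterion is easy to state. For $w\in W$ of order $p$, let $c(w)$ be the number of Jordan blocks of size greater than one of $w$ on $V$. Let $W(w)$ be the subgroup of $W$ that fixes every vector in $V^w$. Write $\Aff=\Fp\rtimes\Fp^\times$ for the affine group of the line.

\begin{defn}\label{def:adm}
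A subgroup $W\leq GL(V)$ is \emph{admissible} if it lifts and, for every $w\in W$ of order $p$, the group $W(w)$ contains a subgroup isomorphic to the direct product of $c(w)$ copies of $\Aff$.
\end{defn}

\begin{mthm}\label{mthm:Invariants}
Let $p$ be an odd prime and let $W\leq GL(V)$. Then $\Fp[V]^W$ is isomorphic, as an algebra over the Steenrod algebra, to the mod $p$ cohomology of a space if and only if $W$ is admissible.
\end{mthm}

Combined with \cite{AW,DMW}, this answers Steenrod's question for normal domains.

\begin{mthm}\label{mthm:Steenrod}
Let $p$ be an odd prime. A normal domain over $\Fp$ is the mod $p$ cohomology ring of a space if and only if it is isomorphic to $\Fp[V]^W$ for an admissible group $W$.
\end{mthm}

Modular rings of invariants are often far from Cohen--Macaulay. Our construction shows that topology excludes this behavior.

\begin{mthm}\label{mthm:CM}
Let $p$ be an odd prime. If $H^*(X;\Fp)$ is a normal domain, then it is Cohen--Macaulay.
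\end{mthm}

Permutation groups always lift, and for them the criterion can be read off from cycle decompositions.

\begin{mthm}\label{mthm:Perm}
Let $p$ be an odd prime and let $W\leq\Sigma_n$. The algebra $\Fp[x_1,\dots,x_n]^W$ is realizable with its Steenrod operations if and only if the following holds: whenever a $p$-cycle $u$ occurs in the cycle decomposition of an element of order $p$ in $W$, the group $W$ contains the normalizer of $\langle u\rangle$ in the symmetric group on the support of $u$.
\end{mthm}

For instance, the invariants of $\Aff\leq\Sigma_p$ and of $PGL_2(p)\leq\Sigma_{p+1}$ are cohomology rings, although for $p\geq5$ these modular groups contain no reflections at all. The invariants of $C_p$, of $PSL_2(p)$, and of the alternating groups of degree at least $p$ are not.

The affine groups arise as follows. A realization $X$ receives a map from $BN$, where $N$ is an extension of $W$ by a discrete torus. Each subgroup $Q\leq N$ then acquires the fusion induced by $X$, in the sense of \cite{BLO2,RS}: the automorphisms of $Q$ that preserve the map $BQ\to X$ up to homotopy. Every elementary abelian subgroup has to be fused into the torus. We show that this forces $SL_2(p)$ to act on certain extraspecial subgroups, and the diagonal matrices of $SL_2(p)$ must then be visible in $W$.

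For the converse we prove that every $p$-subgroup of an admissible group lies in a smallest \emph{standard} subgroup, which is a product of symmetric groups and affine groups acting in the obvious way. We realize the invariants of standard subgroups functorially and glue the results. Several ideas here have precedents. The gluing is modeled on the homotopy colimits of \cite{Ag,No1}, and the use of Galois automorphisms as Adams operations is Quillen's \cite{Qu}. Our building block for $\Aff$ is an amalgam of the kind that underlies the exotic fusion systems of Gonz\'alez--Lozano--Ruiz \cite{GLR} and Oliver--Ruiz \cite{OR}.

Our results concern the existence of realizations. We do not prove that a realization is unique or that its fusion system is saturated, and we do not treat the prime $2$.

\subsection*{Outline}
Section \ref{sec:Lannes} recalls what Lannes's theory says about a realization, and Section \ref{sec:Order} analyzes the groups $W(w)$. In Section \ref{sec:Nec} we show that realizability implies admissibility. Standard subgroups are introduced in Section \ref{sec:Standard} and used in Section \ref{sec:Suf} to prove the converse, which completes the proofs of Theorems \ref{mthm:Invariants} and \ref{mthm:Steenrod}. Theorems \ref{mthm:CM} and \ref{mthm:Perm} are deduced in Section \ref{sec:App}.

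\section{Rings of invariants and Lannes's functor}\label{sec:Lannes}

In this section we attach a torus and a torus normalizer to a realization, and describe two ways to obtain new realizations from a given one. Throughout the paper $p$ is odd and cohomology has coefficients in $\Fp$ unless stated otherwise.

\subsection{Lattices and tori}
A \emph{pair} $(W,L)$ consists of a finitely generated free $\Zp$-module $L$ and a finite subgroup $W\leq GL(L)$. We put $\Q L=\Qp\otimes L$ and $T=\Q L/L$. The subgroup of $T$ annihilated by $p$ is denoted $V$, so that $V\cong L/pL$ and $H^*(BT)=\Fp[V]$. By Minkowski's lemma, an automorphism of finite order of a lattice is trivial if it is trivial modulo $p$. In particular $W$ acts faithfully on $V$. A sublattice is \emph{pure} if it is a direct summand as a $\Zp$-module.

Let $\zeta$ be a primitive $p$-th root of unity, and put $\Oo=\Zp[\zeta]$ and $\pi=\zeta-1$. If $w\in W$ has order $p$, then as a $\langle w\rangle$-module $L$ is a direct sum of copies of $\Zp$, $\Oo$ and $\Zp\langle w\rangle$ \cite[\S34]{CR}. The number of nontrivial summands is $c(w)$. The fixed points of $w$ on the corresponding tori are divisible in the first and third case, and have order $p$ in the second. Hence $T^w$ is the sum of $V^w$ and a divisible group, and $T^w$ is divisible exactly when $L$ is a permutation lattice for $\langle w\rangle$. In that case
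\begin{equation}\label{eq:perm}
 H^2(\langle w\rangle;T)=0 \qquad\text{and}\qquad
 \ker(1+w+\dots+w^{p-1}\colon T\to T)=V^w+(1-w)T .
\end{equation}

\subsection{Realizations}
Let $E$ be an elementary abelian $p$-group and let $\Tl_E$ be Lannes's functor. We use the following results from \cite[\S3]{La}. Suppose that $X$ is simply connected and $p$-complete, with cohomology of finite type. Then homotopy classes of maps $h\colon BE\to X$ correspond bijectively to maps of unstable algebras $H^*(X)\to H^*(BE)$. If the factor of $\Tl_EH^*(X)$ belonging to $h$ is of finite type and zero in degree one, then it is the cohomology of $\Map(BE,X)_h$, and this space is simply connected and $p$-complete.

For $\varphi\in\Hom(E,V)$, let $W_\varphi$ be the pointwise stabilizer of $\varphi(E)$. Let $D=\Fp[y_1^{p^{k_1}},\dots,y_n^{p^{k_n}}]$, where $y_1,\dots,y_n$ is a basis of $V^*$, and suppose that $W$ preserves $D$. Then $\Tl_ED$ is a product of copies of $D$ indexed by $\Hom(E,V)$. Since $\Tl_E$ is exact,
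\begin{equation}\label{eq:T}
 \Tl_E(D^W)\cong\prod_{[\varphi]\in W\backslash\Hom(E,V)}D^{W_\varphi}.
\end{equation}

\begin{defn}
A \emph{realization} of a pair $(W,L)$ consists of a simply connected, $p$-complete space $X$, an extension $N$ of $W$ by the $W$-module $T$, and a map $f\colon BN\to X$, such that $H^*(X)\to H^*(BT)$ is an isomorphism onto $\Fp[V]^W$.
\end{defn}

The next result is due to Adams--Wilkerson and Dwyer--Miller--Wilkerson. We recall the argument, since we need the map $f$.

\begin{prop}[\cite{AW,DMW}]\label{prop:DMW}
If $H^*(X)$ is a normal domain, then $H^*(X)\cong\Fp[V]^W$ as unstable algebras, for some $W\leq GL(V)$. Whenever $H^*(X)\cong\Fp[V]^W$ as unstable algebras, $W$ lifts to a lattice $L$, and the $p$-completion of $X$ is part of a realization of $(W,L)$.
\end{prop}

\begin{proof}
A domain is concentrated in even degrees, as $p$ is odd. So the $p$-completion of $X$ is simply connected and has the same cohomology \cite[VII.3]{BK}, and we replace $X$ by it. By \cite{AW} and \cite[Theorem II]{Wi}, a normal domain with unstable Steenrod operations has the form $D^W$, with $D$ and $W\leq GL(V)$ as above. Let $Y$ be the component of $\Map(BV,X)$ that corresponds to the identity of $V$ in \eqref{eq:T}. Then $H^*(Y)=D$.

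Suppose that some $k_i$ is positive, and let $k$ be the least positive one. The fiber of $Y\to K(\pi_2Y,2)$ has cohomology $\Fp[y_i^{p^{k_i}}\mid k_i>0]$, on which $\beta$ and $\mathcal P^{p^j}$ vanish for all $j<k$. The decomposition of $\mathcal P^{p^k}$ by secondary operations \cite{Li} then shows that $\mathcal P^{p^k}$ vanishes as well. But it sends a generator of degree $2p^k$ to its $p$-th power. This contradiction shows that $D=\Fp[V]$.

It follows that $Y\simeq K(L,2)$ for a lattice $L$ with $L/pL=V$. The group $W$ acts on $Y$ through its action on $BV$, and this lifts $W$ to $L$. Evaluation at the base point gives a map $Y_{hW}\to X$. The fibration $Y_{hW}\to BW$ is classified by an element of $H^3(W;L)\cong H^2(W;T)$. This element defines an extension $N$ together with a map $BN\to Y_{hW}$ over $BW$. The composite $BN\to X$ is the required map $f$.
\end{proof}

The following lemma is immediate from \eqref{eq:T}, Lannes's theorems and naturality.

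\begin{lem}\label{lem:Lannes}
Let $f\colon BN\to X$ be a realization of $(W,L)$, and let $E$ be an elementary abelian $p$-group.
\begin{enumerate}
\item[(a)] The assignment $\varphi\mapsto f\circ B\varphi$ is a bijection from $W\backslash\Hom(E,V)$ to $[BE,X]$.
\item[(b)] Let $N_\varphi\leq N$ be the preimage of $W_\varphi$, and let $X_\varphi$ be the component of $f\circ B\varphi$ in $\Map(BE,X)$. Then $BN_\varphi\simeq\Map(BE,BN)_{B\varphi}\to X_\varphi$ is a realization of $(W_\varphi,L)$.
\end{enumerate}
\end{lem}

\subsection{Adjoining a central torus}
We shall twice use the following comparison.

\begin{lem}\label{lem:Filter}
Let $(W,L)$ be a pair, and let $T_1\leq T$ be a $W$-stable subtorus such that $W$ acts trivially on $T_2=T/T_1$. Suppose that $BT_1\to BT\to BT_2$ maps, over $BT_2$, to a fibration $Y_1\to Y\to BT_2$. Assume that $H^*(Y_1)$ maps isomorphically onto $H^*(BT_1)^W$, and that $H^*(Y)$ maps into $H^*(BT)^W$. Then $H^*(Y)\to H^*(BT)^W$ is an isomorphism, and $H^*(Y)$ is free over $H^*(BT_2)$.
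\end{lem}

\begin{proof}
The group $T_2$ acts trivially on $H^*(BT_1)$, hence on its subring $H^*(Y_1)$. Both Serre spectral sequences are concentrated in even degrees, so they collapse. On associated graded rings, $H^*(Y)\to H^*(BT)$ is therefore an isomorphism onto the invariants of $H^*(BT_2)\otimes H^*(BT_1)$. These invariants contain the associated graded ring of $H^*(BT)^W$, and the lemma follows.
\end{proof}

\begin{lem}\label{lem:Reduce}
Suppose that $(W,L)$ has a realization, and let $w\in W$ have order $p$. Then there is a pair $(W',L')$ that has a realization, with $w\in W'\leq W(w)$, such that
\begin{enumerate}
\item[(a)] $W'$ fixes $(V')^w$ pointwise;
\item[(b)] $L'$ is a permutation lattice for $\langle w\rangle$; and
\item[(c)] the number $c(w)$ is the same for $L'$ as for $L$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $U=V^w$, and let $\varphi\colon U\to V$ be the inclusion, so that $W_\varphi=W(w)$. The realization $\Map(BU,BN)_{B\varphi}\to X_\varphi$ of Lemma \ref{lem:Lannes}(b) is equivariant for the translation action of the topological group $BU$. Embed $U$ in a discrete torus $T_0$, multiply both spaces by $BT_0$, and take homotopy orbits for the antidiagonal action of $BU$. This gives a map
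\[ B\bigl((N_\varphi\times T_0)/U\bigr)\longrightarrow Y, \]
where $Y$ fibers over $B(T_0/U)$ with fiber $X_\varphi$. The group $T'=(T\times T_0)/U$ is a discrete torus, say with lattice $L'$. By Lemma \ref{lem:Filter}, the $p$-completion of $Y$ realizes $(W(w),L')$.

Condition (c) holds because $w$ acts trivially on $L'/L$. Next, $(T')^w=(T^w\times T_0)/U$ is divisible, because $T^w$ is the sum of $U$ and a divisible group. This gives (b). Finally, let $W'$ be the pointwise stabilizer of $(V')^w$ in $W(w)$, and apply Lemma \ref{lem:Lannes}(b) once more.
\end{proof}

\section{Elements of order $p$}\label{sec:Order}

In this section we show that the $p$-local structure of $W(w)$ is bounded above by that of $\Aff^{c(w)}$. Admissibility thus says that $W(w)$ is locally as large as it can be.

Let $(W,L)$ be a pair and let $w\in W$ have order $p$. Let $\Lambda_w\leq L$ be the kernel of $1+w+\dots+w^{p-1}$. It is a pure sublattice, and a free $\Oo$-module of rank $c(w)$ on which $\zeta$ acts as $w$. We have $\Q L=\Q L^w\oplus\Q\Lambda_w$. Put
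\[ Z_w=\pi^{-1}\Lambda_w/\Lambda_w\leq V^w,\qquad P_w=C_{W(w)}(w),\qquad A_w=N_{W(w)}(P_w). \]
The group $Z_w$ has order $p^{c(w)}$ and lies in $(1-w)T$. The proof of the next lemma is a variant of the classical Minkowski--Serre rigidity argument.

\begin{lem}\label{lem:Local}
The group $P_w$ is an elementary abelian Sylow $p$-subgroup of $W(w)$. The group $A_w$ acts trivially on $L^w$. There is an $A_w$-stable decomposition $\Lambda_w=\Lambda_1\oplus\dots\oplus\Lambda_r$ into nonzero $\Oo$-modules, on each of which $P_w$ acts by powers of $\zeta$. Furthermore $|P_w|\leq p^r\leq p^{c(w)}$, and $A_w/P_w$ embeds in $(\Fp^\times)^r$.
\end{lem}

\begin{proof}
An element of $W(w)$ that preserves $L^w$ is trivial on $L^w/pL^w\leq V^w$, hence on $L^w$. In particular $P_w$ acts faithfully on $\Lambda_w$. This action is $\Oo$-linear and trivial on $Z_w$, so each $g\in P_w$ has the form $1+\pi a$ with $a\in\operatorname{End}_\Oo(\Lambda_w)$.

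The eigenvalues of $g$ are roots of unity congruent to $1$ modulo $\pi$, so they are powers of $\zeta$. Thus $a$ is annihilated by the polynomial with roots $(\zeta^j-1)/\pi$, $j\in\Fp$, and these roots are distinct modulo $\pi$. It follows that $\Lambda_w$ is the direct sum of the eigenspaces of $g$, and that $a\equiv0\pmod\pi$ only if $g=1$. The map $g\mapsto(a\bmod\pi)$ is therefore an injective homomorphism to an $\Fp$-vector space. So $P_w$ is elementary abelian, and $\Lambda_w$ is the direct sum of its simultaneous eigenspaces $\Lambda_1,\dots,\Lambda_r$. This gives the bound on $|P_w|$.

The corresponding characters of $P_w$ all take the value $\zeta$ on $w$, so they have distinct kernels. Hence the spaces $\Q\Lambda_i$ are the nontrivial isotypic components of $\Q L$ as a $\Qp P_w$-module, and $L^w=L^{P_w}$. Thus $A_w$ preserves $L^w$, so acts trivially on it, and $A_w$ permutes the $\Lambda_i$. It fixes $Z_w=\bigoplus\pi^{-1}\Lambda_i/\Lambda_i$ pointwise, so it preserves each $\Lambda_i$. Its action on the images of $P_w$ in the groups $GL(\Lambda_i)$ defines a homomorphism $A_w\to(\Fp^\times)^r$. The kernel centralizes $w$, so it is $P_w$. In particular $P_w$ has index prime to $p$ in its normalizer, and is a Sylow subgroup of $W(w)$.
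\end{proof}

We call $u\in W$ a \emph{cycle} if it has order $p$ and $c(u)=1$. In that case $P_u=\langle u\rangle$. For a finite set $\Omega$, we write $\Lambda(\Omega)$ for the sublattice of the permutation lattice $\Zp[\Omega]$ on which the coordinates sum to zero.

\begin{prop}\label{prop:Cycles}
For a pair $(W,L)$, the group $W$ is admissible if and only if
\begin{enumerate}
\item[(A1)] $|P_w|=p^{c(w)}$ for every $w\in W$ of order $p$; and
\item[(A2)] $|A_u|=p(p-1)$ for every cycle $u\in W$.
\end{enumerate}
In this case the following hold.
\begin{enumerate}
\item[(a)] An element $w$ of order $p$ is a product of commuting cycles $u_1,\dots,u_c$ such that $u_j$ acts trivially on $\Lambda_{u_l}$ for $l\neq j$. These cycles are unique up to order, so they are permuted by $C_W(w)$. We have $c=c(w)$ and $\Lambda_w=\bigoplus\Lambda_{u_j}$, and each $u_j$ acts trivially on $L^w$.
\item[(b)] For a cycle $u$ we have $A_u\cong\Aff$, and $\Lambda_u\cong\Lambda(\Fp)$ as an $A_u$-module.
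\end{enumerate}
\end{prop}

\begin{proof}
If $W$ is admissible, then (A1) and (A2) follow from Lemma \ref{lem:Local} and Sylow's theorem. Conversely, assume (A1) and (A2). In Lemma \ref{lem:Local} we then have $r=c(w)$, and $P_w$ contains the element $u_j$ that acts as $w$ on $\Lambda_j$ and trivially on the other summands. This gives the decomposition in (a), and it is preserved by $C_W(w)$ because $P_w$ is.

To prove uniqueness, let $u'$ be a factor in another such decomposition. It commutes with $w$, so it permutes the $\Oo$-lines $\Lambda_j$. The map $u'-1$ has rank one on $\Lambda_w$ over $\Oo$. A map that permutes $p$ of the lines cyclically would give rank at least $p-1\geq2$. So $u'$ is diagonal and moves only one line. There it agrees with $w$, so $u'$ is one of the $u_j$.

For a cycle $u$, Lemma \ref{lem:Local} and (A2) give $A_u=\langle u\rangle\rtimes\Fp^\times\cong\Aff$. The complement acts semilinearly on $\pi^{-1}\Lambda_u$, and trivially modulo $\pi$. By averaging, it fixes a generator. Thus $\Lambda_u\cong\pi\Oo$, with the complement acting as the Galois group. The map $\Zp[\Fp]\to\Oo$, $j\mapsto\zeta^j$, identifies this module with $\Lambda(\Fp)$, which proves (b).

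Finally, $V^w\leq V^{u_j}$, so $A_{u_j}\leq W(w)$. The group $A_{u_j}$ preserves $\Lambda_{u_j}$ and is trivial on $L^{u_j}$, which contains $L^w$ and the other $\Lambda_{u_l}$. Hence the groups $A_{u_j}$ generate their direct product, and $W$ is admissible.
\end{proof}

We refer to $u_1,\dots,u_c$ as the \emph{cycles of $w$}.

\section{Realizability implies admissibility}\label{sec:Nec}

In this section we derive (A1) and (A2) from the existence of a realization. The first condition comes from the fusion of an elementary abelian group. The second comes from the fusion of a nonabelian group, for which we need a lifting result.

\subsection{A lifting lemma}
Let $\Gamma$ be an extension of a finite group by a discrete torus, and let $C$ be a finite $p$-group. Then every map $BC\to B\Gamma^\wedge_p$ is homotopic to one induced by a homomorphism $C\to\Gamma$. This follows from \cite[Theorems 6.3 and 8.10]{BLO3}, since $\Gamma$ is a linear torsion group in any characteristic other than $p$.

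\begin{lem}\label{lem:Lift}
Let $f\colon BN\to X$ be a realization of $(W,L)$. Let $Q$ be a finite $p$-group with an elementary abelian normal subgroup $E$, and let $h\colon BQ\to X$ be a map. Suppose that $h|_{BE}\simeq f\circ B\varphi$, where $\varphi\in\Hom(E,V)$ and $W_\varphi$ has order prime to $p$. Then $h\simeq f\circ B\psi$ for a homomorphism $\psi\colon Q\to N$ that extends $\varphi$.
\end{lem}

\begin{proof}
Put $C=Q/E$, and use a model of $BE$ on which $C$ acts freely with quotient $BQ$. Then maps out of $BQ$ are homotopy fixed points of $C$ on spaces of maps out of $BE$. For $q\in Q$ we have $h|_{BE}\circ Bc_q\simeq h|_{BE}$, so $\varphi\circ c_q$ is $W$-conjugate to $\varphi$ by Lemma \ref{lem:Lannes}(a). Hence $C$ preserves both $X_\varphi$ and $Y=\Map(BE,BN)_{B\varphi}\simeq BN_\varphi$.

The equivariant map $Y\to X_\varphi$ is a mod $p$ equivalence, because $|W_\varphi|$ is prime to $p$. So is $Y_{hC}\to(X_\varphi)_{hC}$. The source is $B\Gamma$ for an extension $\Gamma$ of $C$ by $N_\varphi$. The target is $p$-complete, since $X_\varphi$ is $p$-complete and $C$ is a $p$-group \cite[II.5]{BK}.

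The map $h$ corresponds to a section of $(X_\varphi)_{hC}\to BC$. By the result just quoted, this section is freely homotopic to one that comes from a splitting of $\Gamma\to C$. Freely homotopic sections define maps $BQ\to X$ that agree, up to homotopy, after an inner automorphism of $Q$. They therefore define homotopic maps. So $h$ lifts to a map $BQ\to BN$ whose restriction to $BE$ lies in $Y$. After a conjugation in $N$, this lift is induced by a homomorphism that extends $\varphi$.
\end{proof}

\subsection{The fusion argument}

\begin{thm}\label{thm:Nec}
If a pair $(W,L)$ has a realization, then $W$ is admissible.
\end{thm}

\begin{proof}
Let $w\in W$ have order $p$, and put $c=c(w)$. By Lemma \ref{lem:Local} and Proposition \ref{prop:Cycles}, it suffices to prove two things. First, $p^c$ divides $|W(w)|$. Second, if $c=1$, then every automorphism of $\langle w\rangle$ is induced by an element of $W(w)$. By Lemma \ref{lem:Reduce} we may assume that $W$ fixes $U=V^w$ pointwise, and that $L$ is a permutation lattice for $\langle w\rangle$. Let $f\colon BN\to X$ be a realization, and note that $U$ is central in $N$.

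\smallskip\noindent\emph{Step 1: the order of $W$.}
By \eqref{eq:perm}, there is an element $x\in N$ of order $p$ over $w$. Put $E=U\times\langle x\rangle$. By Lemma \ref{lem:Lannes}(a), we have $f|_{BE}\simeq f\circ B\varphi$ for some $\varphi\colon E\to V$. The restriction of $\varphi$ to $U$ is $W$-conjugate to the inclusion, hence equal to it. Put $v=\varphi(x)$, so that $W_\varphi$ is the stabilizer $W_v$.

Given $z\in Z_w$, choose $t\in T$ with $(1-w)t=z$. Conjugation by $t$ is an automorphism of $E$ that sends $x$ to $zx$, and it preserves $f|_{BE}$ up to homotopy. By Lemma \ref{lem:Lannes}(a) again, there is $g\in W$ with $gv=v+z$. Let $W_1$ be the stabilizer of the coset $v+Z_w$. Since $W$ fixes $Z_w$, the map $g\mapsto gv-v$ is a homomorphism, and we obtain an exact sequence
\begin{equation}\label{eq:W1}
 1\longrightarrow W_v\longrightarrow W_1\longrightarrow Z_w\longrightarrow 0 .
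\end{equation}
Thus $p^c$ divides $|W|$, as required. By Lemma \ref{lem:Local} it is the full power of $p$ in $|W|$. So $W_v$ has order prime to $p$, and $W_1$ contains a Sylow $p$-subgroup of $W$.

\smallskip\noindent\emph{Step 2: an exotic automorphism.}
From now on let $c=1$. After replacing $\varphi$ by a $W$-conjugate, we have $W_1=W_v\rtimes\langle w\rangle$. Then $(w-1)v$ generates $Z_w$. Put
\[ E'=\varphi(E)=U\oplus\langle v\rangle \qquad\text{and}\qquad Q=E'\langle x\rangle\leq N. \]
The group $Q$ is the central product of $U$ and an extraspecial group of order $p^3$, and it contains $E$ as a normal subgroup. By Lemma \ref{lem:Lift}, there is a homomorphism $\psi\colon Q\to N$ with $f\circ B\psi\simeq f|_{BQ}$, which is the identity on $U$ and sends $x$ to $v$.

The element $x'=\psi(v)$ satisfies $[x',v]=[v,x]$, which generates $Z_w$. So $x'$ has order $p$ and lies over an element of order $p$ in $W_1$. We are free to conjugate $\psi$ by elements of $N_\varphi$, since these centralize $E'$. By Sylow's theorem we can thus arrange that $x'=tx^j$, with $t\in T$ and $j\in\Fp^\times$. As $x'$ has order $p$, the element $t$ is annihilated by $1+w+\dots+w^{p-1}$. By \eqref{eq:perm}, a further conjugation by an element of $T$ gives $x'\in Ux^j$. Now $\psi$ is an automorphism of $Q$ that interchanges the lines of $Q/U\cong\Fp^2$ spanned by $v$ and by $x$.

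\smallskip\noindent\emph{Step 3: the normalizer of $\langle w\rangle$.}
Let $\mathcal A$ be the group of automorphisms $\alpha$ of $Q$ that are the identity on $U$ and satisfy $f|_{BQ}\circ B\alpha\simeq f|_{BQ}$. It contains $\psi$. Since $(w-1)^2v=0$ and $p\geq3$, the vector $v$ is annihilated by $1+w+\dots+w^{p-1}$. By \eqref{eq:perm} there is $t\in T$ with $(1-w)t\in v+U$. Conjugation by $t$ belongs to $\mathcal A$, and acts on $Q/U$ as a transvection that fixes $v$. Its conjugate by $\psi$ is a transvection that fixes $x$. These two transvections generate $SL_2(p)$.

For each $\lambda\in\Fp^\times$ there is therefore some $\alpha\in\mathcal A$ with $\alpha(v)\in\lambda v+U$. By Lemma \ref{lem:Lannes}(a), the restriction of $\alpha$ to $E'\leq V$ is induced by an element $g\in W$. This element normalizes $W_1$. By the Frattini argument, we can multiply it by an element of $W_1$ so that it normalizes $\langle w\rangle$, and we still have $gv\in\lambda v+U$. Write $gwg^{-1}=w^\mu$. Then
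\[ (w-1)v=g(w-1)v=(w^\mu-1)gv=\mu\lambda\,(w-1)v, \]
so $\mu=\lambda^{-1}$. Hence every automorphism of $\langle w\rangle$ is induced by an element of $W$.
\end{proof}

\section{Standard subgroups}\label{sec:Standard}

In this section $(W,L)$ is a pair with $W$ admissible. We show that the $p$-subgroups of $W$ are controlled by subgroups that act on $L$ like permutation groups.

\begin{defn}\label{def:Standard}
A subgroup $H\leq W$ is \emph{standard} if it is a direct product $H_1\times\dots\times H_r$, with $r\geq0$, of permutation groups on sets $\Omega_1,\dots,\Omega_r$, subject to the following conditions.
\begin{enumerate}
\item[(i)] For each $i$, either $|\Omega_i|=p$ and $H_i$ is an affine group $\Aff$, or $|\Omega_i|=p^k$ with $k\geq2$ and $H_i=\Sym(\Omega_i)$.
\item[(ii)] As $H$-modules, $\Q L\cong\Q L^H\oplus\Q\Lambda(\Omega_1)\oplus\dots\oplus\Q\Lambda(\Omega_r)$.
\item[(iii)] For each $p$-cycle $u\in H_i$, the group $A_u$ is contained in $H_i$ and is the normalizer of $\langle u\rangle$ in $\Sym(\supp u)$.
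\end{enumerate}
\end{defn}

The $p$-cycles of the $H_i$ are cycles of $W$, by (ii). By the uniqueness in Proposition \ref{prop:Cycles}(a), the cycles of an element of order $p$ in $H$ are its $p$-cycles as a permutation.

We use some elementary facts about the groups in (i). All their automorphisms are inner, and their subgroups of index $|\Omega_i|$ are the point stabilizers. They act $2$-transitively, so $\Q\Lambda(\Omega_i)$ is absolutely irreducible and the $H_i$-set $\Omega_i$ has no nontrivial automorphism. A $p$-cycle acts trivially on every $H_i$-set with fewer than $|\Omega_i|$ elements. In particular, the factors $H_i$ and the sets $\Omega_i$ are canonically determined by $H$.

\begin{lem}\label{lem:Pure}
For a standard subgroup $H$, the isomorphism in \textup{(ii)} can be chosen so that $\bigoplus\Lambda(\Omega_i)$ is a pure sublattice of $L$.
\end{lem}

\begin{proof}
Let $u\in H_i$ be a $p$-cycle. By (iii) and Proposition \ref{prop:Cycles}(b), the lattice $\Lambda_u$ is a scalar multiple of $\Lambda(\supp u)$. Rescale so that they are equal. By conjugacy they are then equal for every $p$-cycle in $H_i$. Hence $\Lambda=\bigoplus\Lambda(\Omega_i)$ is contained in $L$.

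Choose $w\in H$ of order $p$ with no fixed point in any $\Omega_i$, and let $u_1,\dots,u_c$ be its cycles. If the map $\Lambda/p\Lambda\to L/pL$ had a kernel, that kernel would contain a nonzero vector fixed by $w$. Such a vector is constant on the support of each $u_j$, so it comes from $\bigoplus\Lambda(\supp u_j)=\Lambda_w$. This is impossible, because $\Lambda_w$ is pure in $L$.
\end{proof}

\begin{thm}\label{thm:Hull}
Every $p$-subgroup $Q\leq W$ is contained in a smallest standard subgroup $H(Q)$.
\end{thm}

\begin{proof}
We use induction on $|Q|$, starting with $H(1)=1$. Let $Q_0$ be a normal subgroup of index $p$ in $Q$, and put $H_0=H(Q_0)$. Being canonical, $H_0$ is normalized by $Q$. If $Q\leq H_0$ there is nothing to prove, so assume otherwise.

\smallskip\noindent\emph{Step 1: a generator of order $p$.}
An element $y\in Q\smallsetminus Q_0$ permutes the factors of $H_0$ in orbits of length $1$ or $p$. If $y$ normalizes a factor $H_i$, then it acts on $\Q\Lambda(\Omega_i)$ as an element of $H_i$ times a root of unity in $\Qp$. The root of unity is $1$, because $y$ is a $p$-element. We can therefore multiply $y$ by an element of $H_0$ so that it acts trivially on all these summands.

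In each orbit of length $p$, multiply $y$ by the inverse of the component of $y^p\in H_0$ in one of the factors. Then $y^p$ becomes trivial on that factor's summand. As $y^p$ commutes with $y$, it becomes trivial on the whole orbit. We now have an element $y$ of order $p$ with $H_0Q=H_0\langle y\rangle$.

Let $y_1,\dots,y_c$ be the cycles of $y$. We call the $\Oo$-modules $\Lambda_{y_l}$ the \emph{lines} of $y$, and put $F=\Qp(\zeta)$.

\smallskip\noindent\emph{Step 2: the cycles attached to an orbit.}
Fix an orbit of length $p$. Write its factors as $H^j$, for $j\in\Fp$, acting on sets $\Omega\times\{j\}$ in such a way that $y$ sends $(a,j)$ to $(a,j+1)$. Let $\Delta\leq\prod H^j$ be the diagonal subgroup. It commutes with $y$, so it permutes the lines. As an $F\Delta$-module, $\Q\Lambda_y$ is the sum of one copy of $F\otimes\Lambda(\Omega)$ and a trivial module.

By Lemma \ref{lem:Pure}, the lattice $\Lambda(\Omega)\otimes\Lambda(\Fp)$ is a pure sublattice of $\Lambda_y$. Hence an element $d\in\Delta$ that is a $p$-cycle on $\Omega$ acts nontrivially on $\Lambda_y/\pi\Lambda_y$. An element of order $p$ that preserves every line is trivial modulo $\pi$, so $d$ moves some line.

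The $\Delta$-orbit of that line spans a module induced from a linear character. This module contains $F\otimes\Lambda(\Omega)$, and by Frobenius reciprocity it contains the trivial module at most once. It has dimension at least $|\Omega|$, since $d$ acts nontrivially on the orbit. So it does contain the trivial module. Therefore the linear character is trivial and the orbit is isomorphic to $\Omega$. We index the corresponding cycles as $y_a$, for $a\in\Omega$. The group $\Delta$ acts trivially on all other lines.

Let $\Delta'$ be the diagonal subgroup for a different orbit of factors. It commutes with $\Delta$, so it preserves the set of lines $\Lambda_{y_a}$. It then preserves each of them, since the $\Delta$-set $\Omega$ has no nontrivial automorphism. It is trivial on $F\otimes\Lambda(\Omega)$, so it is trivial on each of these lines. Thus different orbits give disjoint sets of cycles.

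A vector of $\Q\Lambda_y$ that is fixed by all the diagonal subgroups lies in $\Q L^{H_0}$. This applies to the $\Delta$-fixed $F$-line $M_0$ in $\bigoplus_a\Q\Lambda_{y_a}$. It also applies to the lines of the \emph{remaining} cycles, those not attached to any orbit.

\smallskip\noindent\emph{Step 3: a larger symmetric group.}
Put
\[ M=M_0\oplus\bigoplus_{j\in\Fp}\Q\Lambda(\Omega\times\{j\}). \]
It contains all the lines $\Lambda_{y_a}$. As a module for $(\prod H^j)\rtimes\langle y\rangle$ it is isomorphic to $\Q\Lambda(\Omega\times\Fp)$, and the isomorphism can be rescaled on $M_0$ by any element of $F^\times$.

The stabilizer of $a$ in $\Delta$ fixes $\Lambda_{y_a}$ pointwise. Its fixed vectors in $(1-y)M=(F\otimes\Lambda(\Omega))\oplus M_0$ form an $F$-plane, which meets each of the two summands in a line. The $F$-line $\Q\Lambda_{y_a}$ is neither of these two, since its $\Delta$-translates span $(1-y)M$. So we can rescale the isomorphism in such a way that
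\[ \Q\Lambda_{y_a}=\Q\Lambda(\{a\}\times\Fp) \]
for one $a$, and then by $\Delta$-equivariance for all $a$. Now $y_a$ agrees with $y$ on its own line, and is trivial on the other lines and on $L^y$. Hence it acts on $M$ as the $p$-cycle on $\{a\}\times\Fp$.

Let $J$ be the subgroup of $W$ generated by the $H^j$ and the $y_a$. It preserves $M$ and is trivial on $\Q L/M$, so it acts faithfully on $M$. It is therefore a permutation group on $\Omega\times\Fp$. The commutator of two cycles whose supports meet in one point is a $3$-cycle. Applying this to the powers of the $y_a$ and the $p$-cycles in the $H^j$, we get a family of $3$-cycles whose supports connect $\Omega\times\Fp$. Such a family generates the alternating group. Each $H^j$ contains an odd permutation, so $J=\Sym(\Omega\times\Fp)$. Condition (iii) holds for the $p$-cycles in the $H^j$, hence by conjugacy for all $p$-cycles in $J$.

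\smallskip\noindent\emph{Step 4: conclusion.}
Let $H$ be generated by three kinds of groups: the group $J$ for each orbit of length $p$, the factors $H_i$ of $H_0$ normalized by $y$, and the groups $A_{y_l}$ for the remaining cycles. The corresponding subspaces $M$, $\Q\Lambda(\Omega_i)$ and $\Q\Lambda_{y_l}$ are independent, by Step 2.

Each of these groups acts trivially on the subspaces belonging to the others. For the factors of $H_0$ this holds because the other subspaces lie in the sum of $\Q L^{H_0}$ and the summands of other factors. For the $y_a$ and the $A_{y_l}$ it holds because the other subspaces lie in the sum of $\Q L^y$ and other lines. So $H$ is the direct product of these groups, and is standard. It contains $H_0$ and $y$, and thus contains $Q$.

If $H'$ is any standard subgroup containing $Q$, then it contains $H_0$ by induction, and hence $y$. The cycles of $y$ are its $p$-cycles in $H'$, so by (iii) the group $H'$ contains every $A_{y_l}$. Thus $H\leq H'$.
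\end{proof}

\section{Admissibility implies realizability}\label{sec:Suf}

We continue to assume that $W$ is admissible. In this section we attach to each standard subgroup $H$ a discrete group $G_H$ with cohomology $\Fp[V]^H$, and glue the classifying spaces of these groups.

\subsection{The building blocks}
Choose an odd prime $\ell$ that is a primitive root modulo $p^2$, and put $\K=\mathbb F_\ell(\mu_{p^\infty})$. Its Galois group over $\mathbb F_\ell$ is $\Zp^\times$, acting on $\mu_{p^\infty}$ by powers. We fix an isomorphism $\mu_{p^\infty}\cong\Qp/\Zp$.

Let $\Omega$ be a set of order $n=p^k$, with $k\geq1$. Let $G(\Omega)$ be the group of automorphisms of $\K^\Omega$ of determinant $\pm1$. It contains the permutation matrices and the diagonal torus $T(\Omega)=\Lambda(\Omega)\otimes\mu_{p^\infty}$. Write $S=H^*(BT(\Omega))$.

By Quillen \cite{Qu}, the cohomology of $GL_n(\K)$ restricts isomorphically onto the symmetric polynomials $\Fp[c_1,\dots,c_n]$. Since $\K^\times$ is $p$-divisible, $GL_n(\K)$ is generated by $SL_n(\K)$ and the scalars. So the determinant fibration has trivial monodromy, and the cohomology of $SL_n(\K)$ is $\Fp[c_2,\dots,c_n]$. The same is true of $G(\Omega)=SL_n(\K)\times\{\pm1\}$. The elements $c_2,\dots,c_n$ form a system of parameters in $S$ whose polynomial degrees have product $n!$, and $\Sym(\Omega)$ acts faithfully. They therefore generate the invariants \cite[Proposition 16]{Ke}, and restriction gives
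\begin{equation}\label{eq:Quillen}
 H^*(BG(\Omega))\cong S^{\Sym(\Omega)}=\Fp[c_2,\dots,c_n].
\end{equation}

For a factor $(H,\Omega)$ as in Definition \ref{def:Standard}(i) we now define a group $K(\Omega)$. If $H$ is symmetric of degree at least $p^2$, put $K(\Omega)=G(\Omega)$.

If $H$ is affine, let $\Gamma\leq G(\Omega)$ be the extraspecial group of order $p^3$ generated by the translations in $H$ and the diagonal matrices whose entries form an affine function $\Omega\to\mu_p$. Let $N(\Gamma)$ be its normalizer in $G(\Omega)$. Let $M\leq G(\Omega)$ be the monomial subgroup, and let $M_H\leq M$ be the preimage of $H$. An element of $M$ that normalizes $\Gamma$ normalizes the translation group, so $I=M\cap N(\Gamma)$ lies in $M_H$. Define $K(\Omega)$ as the amalgamated product
\[ K(\Omega)=M_H*_I N(\Gamma). \]

In both cases $K(\Omega)$ contains $T(\Omega)\rtimes H$, and the scalars $\mu_n=T(\Omega)^H$ are central. The Galois group $\Zp^\times$ acts on $K(\Omega)$, trivially on $H$ and by scalars on $T(\Omega)$. There is a Galois-equivariant homomorphism $K(\Omega)\to G(\Omega)$ that is the identity on $T(\Omega)\rtimes H$.

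\begin{lem}\label{lem:Block}
Restriction is an isomorphism $H^*(BK(\Omega))\to S^H$.
\end{lem}

\begin{proof}
By \eqref{eq:Quillen} we may assume that $H$ is affine. We use the decomposition of $BSU(p)$ that results from \cite{JMO,Ol} and is written out in \cite{BCL}. It says that the homotopy pushout of the classifying spaces of the monomial subgroup of $SU(p)$ and of the normalizer of $\Gamma$, over that of their intersection, is mod $p$ equivalent to $BSU(p)$.

The normalizer of $\Gamma$ in $SU(p)$ is the finite group $\Gamma.SL_2(p)$. It consists of matrices over $\mathbb Z[\mu_{p^2},1/p]$, and reduction modulo $\ell$ maps it isomorphically onto the normalizer of $\Gamma$ in $SL_p(\K)$. Over both $\mathbb C$ and $\K$, the monomial group is mod $p$ equivalent to its subgroup with nonzero entries in $\pm\mu_{p^\infty}$, and this subgroup contains the intersection. The central factor $\{\pm1\}$ does not affect cohomology. So for $K'=M*_IN(\Gamma)$, restriction gives an isomorphism $H^*(BK')\cong S^{\Sym(\Omega)}$.

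Now $BK'$ is the homotopy pushout of $BM\leftarrow BM_H\to BK(\Omega)$. By excision,
\[ H^*(BK',BK(\Omega))\cong H^*(BM,BM_H). \]
The right side is the abutment of a spectral sequence with $E_2$-term $H^*(\Sym(\Omega),H;S)$. Since $H$ is the normalizer of a Sylow subgroup of order $p$, restriction from $\Sym(\Omega)$ to $H$ is an isomorphism in positive degrees for all $\Fp$-module coefficients. So the $E_2$-term is concentrated in the first column, where it equals $S^H/S^{\Sym(\Omega)}$. The relative cohomology thus lies in odd degrees. The long exact sequence of the pair becomes
\[ 0\longrightarrow S^{\Sym(\Omega)}\longrightarrow H^*(BK(\Omega))\longrightarrow S^H/S^{\Sym(\Omega)}\longrightarrow0, \]
in which the map onto the quotient is induced by restriction to the torus. The lemma follows.
\end{proof}

\subsection{The groups $G_H$}
Let $H=H_1\times\dots\times H_r$ be standard. Let $L_i$ be the intersection of $L$ with the summand $\Q\Lambda(\Omega_i)$, and let $T_i\leq T$ be the corresponding subtorus. By Lemma \ref{lem:Pure} there is an $H_i$-isomorphism $\theta\colon\Lambda(\Omega_i)\to L_i$. It is unique up to $\Zp^\times$, and we call it a \emph{framing}.

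To avoid choosing a framing, let $K_i$ be the set of pairs $(\theta,k)$, with $\theta$ a framing and $k\in K(\Omega_i)$, modulo the relation $(\theta a,k)\sim(\theta,a\cdot k)$ for $a\in\Zp^\times$. This is a group isomorphic to $K(\Omega_i)$, and it contains $T_i\rtimes H_i$ canonically.

By Lemma \ref{lem:Pure}, the subtorus $T_H=\sum T_i$ is the direct product of the $T_i$. We have $T=T_H+T^H$, and $T_H\cap T^H$ is central in $\prod K_i$. Define $G_H$ as the central product
\[ G_H=(K_1\times\dots\times K_r\times T^H)/(T_H\cap T^H), \]
in which the two copies of $T_H\cap T^H$ are identified. It contains $T\rtimes H$, and $G_1=T$.

\begin{prop}\label{prop:GH}
\begin{enumerate}
\item[(a)] Restriction to $T$ is an isomorphism $H^*(BG_H)\to\Fp[V]^H$.
\item[(b)] An element $g\in W$ induces an isomorphism $G_H\to G_{gHg^{-1}}$ that extends its action on $T\rtimes H$. For $g\in H$ this is conjugation by $g$.
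\item[(c)] An inclusion $H\leq H'$ of standard subgroups induces a homomorphism $G_H\to G_{H'}$ that extends the inclusion of $T\rtimes H$ in $T\rtimes H'$.
\end{enumerate}
The maps in \textup{(b)} and \textup{(c)} are compatible with composition and with each other.
\end{prop}

\begin{proof}
The group $G_H$ is an extension of $T/T_H$ by $\prod K_i$. So (a) follows from Lemma \ref{lem:Block}, the K\"unneth theorem and Lemma \ref{lem:Filter}.

The construction involves no choices, which gives the isomorphism in (b). An element of $H_i$ fixes every framing and permutes $\Omega_i$, so it acts on $K_i$ as conjugation by its permutation matrix. In the affine case this uses that $H_i$ lies in the amalgamated subgroup.

For (c), consider the action of a factor $H_i$ on the disjoint union of the sets $\Omega'_j$ that belong to $H'$. By Definition \ref{def:Standard}(ii), the permutation module is the sum of $\Q\Lambda(\Omega_i)$ and a trivial module. So there is exactly one nontrivial orbit, and it is uniquely isomorphic to $\Omega_i$. We regard $\Omega_i$ as a subset of some $\Omega'_j$. The other factors of $H$ fix $\Q\Lambda(\Omega_i)$, so these subsets are disjoint. A framing of $H'_j$ restricts to a framing of $H_i$.

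If $H'_j$ is affine, then $H_i=H'_j$ and $K_i=K'_j$. Otherwise the Galois-equivariant composite
\[ K(\Omega_i)\longrightarrow G(\Omega_i)\longrightarrow G(\Omega'_j)=K(\Omega'_j), \]
whose second map is the block inclusion, defines a homomorphism $K_i\to K'_j$. The images of different $K_i$ commute. An element of $T^H$ is the sum of an element of $T^{H'}$ and a tuple of diagonal matrices that are constant on each $\Omega_i$, so it commutes with all these images. We thus get a homomorphism $G_H\to G_{H'}$. The compatibilities are clear from the construction.
\end{proof}

\subsection{Gluing}
Let $\Cc$ be the category whose objects are the $W$-sets $W/H$, with $H$ standard, and whose morphisms are the $W$-maps. For an object $O$ of $\Cc$, define a groupoid $\Gg(O)$ with object set $O$ and morphism sets
\[ \Mor(o,o')=\{g\in W\mid go=o'\}\times_{W_o}G_{W_o}, \]
where $W_o$ is the stabilizer of $o$. Composition is given by
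\[ [g',k']\circ[g,k]=[g'g,\;g^{-1}(k')\,k]. \]
This is well defined by Proposition \ref{prop:GH}(b). By Proposition \ref{prop:GH}(c), the assignment $O\mapsto\Gg(O)$ is a functor from $\Cc$ to groupoids. The groupoid $\Gg(W/H)$ is connected, with automorphism group $G_H$. Put
\[ X=\hocolim_{O\in\Cc}B\Gg(O). \]
The object $W/1$ provides a map $BT\to X$.

\begin{thm}\label{thm:Suf}
The map $H^*(X)\to H^*(BT)$ is an isomorphism onto $\Fp[V]^W$.
\end{thm}

\begin{proof}
Every automorphism group in $\Gg(O)$ contains $T$, and the morphism $[g,1]$ conjugates $T$ as $g$ does. By Proposition \ref{prop:GH}(a), restriction to these tori is an isomorphism
\[ H^*(B\Gg(O))\cong\operatorname{Map}_W(O,\Fp[V]), \]
natural in $O$. The $E_2$-term of the Bousfield--Kan spectral sequence \cite[XII]{BK} for $H^*(X)$ is therefore the cohomology of $\Hom_W(C_*(\mathcal E),\Fp[V])$. Here $\mathcal E=\hocolim_{O\in\Cc}O$, which is a $W$-complex, and $C_*$ denotes chains with coefficients in $\Fp$.

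We evaluate this term by the usual transfer argument (cf.~\cite{We}). For a $p$-subgroup $Q\leq W$, the fixed-point set $\mathcal E^Q$ is the nerve of the category of pairs $(O,o)$ with $o\in O^Q$. That category is equivalent to the poset of standard subgroups containing $Q$. By Theorem \ref{thm:Hull} the poset has a least element, so $\mathcal E^Q$ is contractible. Hence $\mathcal E$ is equivariantly contractible for a Sylow $p$-subgroup $P$ of $W$, and the augmented complex $\Hom_P(C_*(\mathcal E),\Fp[V])$ is exact. The corresponding complex for $W$ is a retract of it, so it is exact too.

Thus the $E_2$-term is concentrated in the zeroth column, where it equals $\Fp[V]^W$. The edge homomorphism is restriction to $BT$.
\end{proof}

\subsection{Proof of Theorems \ref{mthm:Invariants} and \ref{mthm:Steenrod}}
If $H^*(X)\cong\Fp[V]^W$ as algebras over the Steenrod algebra, then $W$ lifts and has a realization by Proposition \ref{prop:DMW}, so it is admissible by Theorem \ref{thm:Nec}. Conversely, if $W$ is admissible, choose a lift and apply Theorem \ref{thm:Suf}. The isomorphism there is induced by a map of spaces, so it respects Steenrod operations. This proves Theorem \ref{mthm:Invariants}. Theorem \ref{mthm:Steenrod} follows from it and the first statement of Proposition \ref{prop:DMW}. \qed

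\section{Applications}\label{sec:App}

In this section we deduce the remaining theorems of the introduction and illustrate the criterion.

\subsection{Proof of Theorem \ref{mthm:CM}}
By Theorem \ref{mthm:Steenrod} we have $H^*(X)\cong\Fp[V]^W$ with $W$ admissible. Choose a lift of $W$ and a Sylow $p$-subgroup $P$, and put $H=H(P)$. The index of $H$ is prime to $p$, so $\Fp[V]^W$ is a direct summand of the finite $\Fp[V]^W$-module $\Fp[V]^H$. It is therefore enough to show that $\Fp[V]^H$ is Cohen--Macaulay.

By Lemma \ref{lem:Filter}, applied as in Proposition \ref{prop:GH}(a), this ring is free over a polynomial subring, and its quotient by the variables of that subring is $\bigotimes_iH^*(BT_i)^{H_i}$. So it suffices to treat a single factor, that is, the ring $S^H$ of Lemma \ref{lem:Block}.

For a symmetric factor, $S^H$ is polynomial by \eqref{eq:Quillen}. For an affine factor, put $\Sigma=\Sym(\Omega)$. A Sylow $p$-subgroup of $\Sigma$ fixes one point of $\Sigma/H$ and acts freely on the rest. Hence the permutation module $\Fp[\Sigma/H]$ is the sum of a trivial module and a projective module. So $S^H=\Hom_\Sigma(\Fp[\Sigma/H],S)$ is the sum of $S^\Sigma$ and a summand of a finite direct sum of copies of $S$. As $S$ is free over the polynomial ring $S^\Sigma$, so is $S^H$. \qed

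\subsection{Proof of Theorem \ref{mthm:Perm}}
The group $W$ lifts to the permutation lattice. Let $w\in W$ have order $p$, with $p$-cycles $u_1,\dots,u_c$ as a permutation. Then $c(w)=c$ and
\[ W(w)=W\cap\prod_j\Sym(\supp u_j). \]
If $W$ satisfies the stated condition, this group contains $\Aff^c$, so $W$ is admissible. Conversely, let $W$ be admissible. Then (A1) forces $P_w=\prod\langle u_j\rangle$, so each $u_j$ lies in $W$. By (A2), the group $A_{u_j}$ is the full normalizer of $\langle u_j\rangle$ in $\Sym(\supp u_j)$. The result now follows from Theorem \ref{mthm:Invariants}. \qed

\subsection{Examples}

\begin{example}
Suppose that $p$ divides $|W|$ and $\Fp[V]^W$ is realizable. By Proposition \ref{prop:Cycles}, the group $W$ contains a cycle. By Theorem \ref{thm:Hull}, its Sylow $p$-subgroup is a product of iterated wreath products of $C_p$. In particular, modular vector invariants $\Fp[V^{\oplus m}]^W$ with $m\geq2$ are never realizable with their Steenrod operations, since no element acts as a cycle.
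\end{example}

\begin{example}
Let $W=GL_n(p)$ with $n\geq2$, and let $w$ be a transvection. If $W$ lifts, the nontrivial Jordan blocks of $w$ have size at least $p-1$, so $p=3$. The group $W(w)$ has order divisible by $p^{n-1}$, so Lemma \ref{lem:Local} gives $n=2$. The group $GL_2(3)$ does lift, and $W(w)\cong\Sigma_3$. So in rank at least two the Dickson algebra is realizable only for $(n,p)=(2,3)$. This recovers results of Smith--Switzer \cite{SS} and Zabrodsky \cite{Za}.
\end{example}

\begin{example}
Let $p\geq5$ and $1\leq m<p$, and let $W=\Aff\wr\Sigma_m\leq\Sigma_{pm}$. Every element of order $p$ lies in the base group, so $W$ is admissible. More generally, so is every subgroup of $W$ that contains the base group. None of these groups contains a reflection. Their invariants are cohomology rings of spaces that are covered neither by the Clark--Ewing construction nor by the polynomial theory. On the other hand, $\Aff\wr\Sigma_p$ is not admissible, because it does not contain the individual cycles of an element that permutes the $p$ blocks cyclically.
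\end{example}

\end{document}
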